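\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newenvironment{preuve}[1][]
{\vskip 2mm \noindent\emph{\bf Proof#1. }}{$\Box$ \vskip 2mm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\arccosh}{arccosh}

\begin{document}

\title{\bf Systoles and short geodesics of\\ all smooth complex plane curves}
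\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth complex plane curve of degree $d\geq 4$ has hyperbolic systole less than $10.76$. Moreover its injectivity radius has an exponential tail, and it has a pants decomposition in which only a proportion $O(R^{-1/4})$ of the geodesics are longer than $R$, uniformly in the curve and in $d$ (Theorem~\ref{main}). As a consequence, the logarithm in Gromov's systolic inequality disappears for every conformal metric on a plane curve (Corollary~\ref{conformal}). For the Fubini--Study metric, the loops shorter than $R/\sqrt d$ span the whole homology up to a proportion $O(R^{-1/6})$ (Theorem~\ref{fubini}). This gives a deterministic counterpart to a theorem of D.~Gayet on random curves. The main tool is a conformally invariant partition theorem of optimal order, which we prove with random pencils (Theorem~\ref{partition}). The qualitative results extend to the curves cut out by sections of vector bundles on any projective manifold (Theorem~\ref{general}). We also bound the systole of curves on K3 surfaces, and obtain a sublinear Clifford inequality in all ranks on very general curves (Corollaries~\ref{special} and~\ref{brill}).
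\end{abstract}

Keywords: systole, plane algebraic curve, hyperbolic surface, pants decomposition, separator, random pencil, Brill--Noether theory.

\textsc{Mathematics subject classification 2020}: 53C23, 14H50, 30F45, 14H60.

\tableofcontents

\section{Introduction}

\subsection{Systoles of plane curves}

A smooth curve $Z\subset \C P^2$ of degree $d\geq 4$ has genus $g=\frac12(d-1)(d-2)$ and carries two natural metrics: its hyperbolic metric, and the restriction of the Fubini--Study metric $g_{FS}$. In large genus, a hyperbolic surface can have a systole of order $\log g$~\cite{BS}, and a random one looks like the hyperbolic plane around most of its points~\cite{Mir}. It is natural to ask whether a plane curve can behave in the same way.

D.~Gayet~\cite{Gay} proved that, with a probability bounded below independently of $d$, a random plane curve contains $cd^2$ homologically independent loops of Fubini--Study length of order $1/\sqrt d$. He proved an analogous statement for Lagrangian submanifolds of hypersurfaces, and deduced that \emph{every} smooth hypersurface contains many disjoint Lagrangians, because all of them are symplectomorphic. This deduction is not available for lengths, since two plane curves of the same degree are in general far from isometric. We show here that short loops are nevertheless present on every plane curve, for a reason which depends only on the complex structure.

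\paragraph{The main result.}
For a compact Riemann surface $Z$ of genus $g\geq 2$, we write $\sys(Z)$ for the systole and $\inj(x)$ for the injectivity radius at $x$ of the hyperbolic metric.

\begin{theorem}\label{main}
There exists $c>0$ such that the following holds for every $d\geq4$, every smooth curve $Z\subset \C P^2$ of degree $d$ equipped with its hyperbolic metric, and every $R\geq 1$.
\begin{enumerate}
\item\label{m1} $\sys(Z)<4\arccosh(\mathrm e^2)<10.76$.
\item\label{m2} The set $\{x\in Z \mid \inj(x)\geq R\}$ has area at most $c\,g\,R\,\mathrm e^{-R/4}$.
\item\label{m3} There is a pants decomposition of $Z$ in which at most $c\,g\,R^{-1/4}$ of the $3g-3$ geodesics are longer than $R$.
\end{enumerate}
\end{theorem}

By a \emph{conformal metric} we mean a tensor locally of the form $\rho^2|dz|^2$, where $\rho\geq0$ is continuous and not identically zero on $Z$.

\begin{corollary}\label{conformal}
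For every $0<\ep<1$ there exists $R>0$ with the following property. For every smooth plane curve $Z$ of genus $g\geq 2$ and every conformal metric of area $A$ on $Z$, there are at least $(1-\ep)g$ pairwise disjoint simple loops of length at most $R\sqrt{A/g}$ whose classes are independent in $H_1(Z,\R)$. These classes have norm at most $R$ in the period lattice of the Jacobian of $Z$.
\end{corollary}

Disjoint loops cannot span more than half of the homology. For the Fubini--Study metric, we reach almost all of it.

\begin{theorem}\label{fubini}
There exists $c>0$ such that for every $d\geq4$, every smooth curve $Z\subset\C P^2$ of degree $d$ and every $R\geq 1$, the loops in $Z$ of Fubini--Study length at most $R/\sqrt d$ span a subspace of $H_1(Z,\R)$ of codimension at most $c\,g\,R^{-1/6}$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item By assertion~\ref{m2} of Theorem~\ref{main}, no sequence of smooth plane curves converges to the hyperbolic plane in the sense of Benjamini and Schramm.
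\item The scale $1/\sqrt d$ is the right one. The uniformly transverse curves of Donaldson~\cite{Don} are graphs at this scale, so their Fubini--Study systole is at least $c/\sqrt d$. For the same reason, the loops of length $\ep/\sqrt d$ found in~\cite{Gay} for small $\ep$ do not exist on every curve.
\item We do not claim that the constant $10.76$ or the exponents of $R$ above are optimal. The partition theorem from which these exponents come is optimal, see Proposition~\ref{sharp}.
\end{enumerate}
\end{remark}

\paragraph{Other results on systoles.}
We know of three kinds of earlier results.
\begin{itemize}
\item For any metric of area $A$ on a surface of genus $g$, Gromov~\cite{Gro} bounded the systole by $c\log g\sqrt{A/g}$. Balacheff, Parlier and Sabourau~\cite{BPS} found $(1-\ep)g$ independent loops satisfying such a bound. By Buser and Sarnak~\cite{BS}, the logarithm is necessary in general. For the Fubini--Study systole of an arbitrary plane curve, the bound recorded by Ancona and Gayet~\cite{AG} is the one given by Gromov's theorem, namely $c\log d/\sqrt d$.
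\item Curves of small gonality have short geodesics. Bavard~\cite{Bav} bounded the systole of hyperelliptic curves by a constant, and Hwang and To~\cite{HT} bounded the systole logarithmically in terms of the gonality. A smooth plane curve has gonality $d-1$, so this gives again a bound of order $\log d$.
\item For random curves, besides~\cite{Gay}, lower bounds for the systole and for the Cheeger constant are proved in~\cite{AG,AG2}.
\end{itemize}

\begin{figure}[h]
\centering
\begin{tabular}{|l|c|c|}
\hline
Parameter & Surfaces of genus $g$ & Smooth plane curves\\
\hline\hline
Largest hyperbolic systole & $\asymp\log g$ \cite{BS,KS} & $<10.76$\\
Largest systole for a conformal & $\asymp \log g$ \cite{Gro,KS} & $O(1)$\\
\quad metric of area $g$ & & \\
Injectivity radius at a typical & $\geq\frac16\log g$ for a random & $O(1)$ for every curve\\
\quad point & surface \cite{Mir} & \\
\hline
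\end{tabular}
\caption{Plane curves compared with arbitrary Riemann surfaces.}
\end{figure}

\subsection{Sections of a holomorphic vector bundle}

Let $X$ be a connected projective manifold of dimension $n\geq2$, $L\to X$ an ample line bundle, $E\to X$ a holomorphic vector bundle of rank $n-1$, and $g_\omega$ a K\"ahler metric on $X$. Following~\cite{Gay}, we call these data an \emph{ample model}. If $s\in H^0(X,E\otimes L^d)$ vanishes transversally and $d$ is large, its zero set $Z(s)$ is a smooth connected curve of genus $g\asymp d^n$.

\begin{theorem}\label{general}
For every ample model there exist $c>0$ and $d_0\geq1$ such that the following holds for every $d\geq d_0$, every $s\in H^0(X,E\otimes L^d)$ vanishing transversally, and every $R\geq1$.
\begin{enumerate}
\item\label{g1} In the hyperbolic surface $Z(s)$, the set $\{\inj\geq R\}$ has area at most $c\,g\,R\,\mathrm e^{-R/2n}$. In particular $\sys(Z(s))$ is bounded independently of $s$ and $d$.
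\item\label{g2} The surface $Z(s)$ has a pants decomposition with at most $c\,g\,R^{-1/2n}$ geodesics longer than $R$.
\item\label{g3} The loops of $g_\omega$-length at most $R/\sqrt d$ span a subspace of $H_1(Z(s),\R)$ of codimension at most $c\,g\,R^{-1/(2n+2)}$.
\end{enumerate}
\end{theorem}

Corollary~\ref{conformal} holds for these curves too, with the same proof.

\subsection{Special divisors and the systole}

The explicit constant of Theorem~\ref{main} comes from a version of Clifford's inequality which involves the systole. Recall that the slope of a vector bundle $F$ is $\deg F/\rk F$.

\begin{theorem}\label{clifford}
Let $Z$ be a compact Riemann surface of genus $g\geq2$, and let $F$ be a semistable vector bundle on $Z$ of slope at most $g-1$. Then
$$\frac{h^0(Z,F)}{\rk F}\leq \frac{g-1}{2\log\cosh\big(\sys(Z)/4\big)}.$$
\end{theorem}

The proof is a short mean value argument, of the kind used by DeGeorge and Wallach~\cite{DW} for limit multiplicities. The inequality can be read in two directions. First, bundles with many sections force short geodesics.

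\begin{corollary}\label{special}
\begin{enumerate}
\item There exists $c>0$ such that for every $n\geq 2$, every smooth complete intersection curve $Z\subset\C P^n$ of genus at least $2$ satisfies $\sys(Z)\leq c\sqrt n$.
\item Every smooth curve $Z$ of genus at least $4$ lying in a primitive class of a K3 surface satisfies $\sys(Z)<4\arccosh(\mathrm e^2)$.
\end{enumerate}
\end{corollary}

The general curve in the second assertion satisfies the Brill--Noether theorem~\cite{Laz}, so its short geodesics are detected by a bundle of rank two. In the other direction, surfaces with a large systole give bounds on the general curve.

\begin{corollary}\label{brill}
There exists $c>0$ such that on a very general curve of genus $g\geq2$, every semistable bundle $F$ of slope at most $g-1$ satisfies
$$h^0(F)\leq c\,\frac{g}{\log g}\,\rk F.$$
\end{corollary}

At slope $g-1$, the bounds we know of which are valid in all ranks are linear in $g$. We refer to~\cite{BF,FL} for higher rank Clifford inequalities.

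\subsection{Cutting a curve into small pieces}

All the assertions which involve the parameter $R$ follow from the next theorem. A \emph{graph} in $Z$ is a finite union of compact real analytic arcs, and its \emph{pieces} are the connected components of its complement. We denote lengths by $\ell$.

\begin{theorem}\label{partition}
For every $n\geq1$ there exists $c_n\geq1$ such that the following holds. Let $Z$ be a compact Riemann surface, $H$ a line bundle of degree $e$ on $Z$, and $D\geq1$ an integer such that
\begin{equation}\label{growth}
h^0(Z,H^j)\geq \binom{n+j}{n}\qquad\text{for } 1\leq j\leq D.
\end{equation}
Equip $Z$ with any conformal metric, of area $A$.
\begin{enumerate}
\item\label{p1} There is a graph $\Gamma$, which is a union of circles, whose pieces $P$ satisfy
$$\ell(\Gamma)\leq c_n\sqrt{AeD},\qquad b_1(\Gamma)\leq c_neD,\qquad \sum_P\area(P)^2\leq c_n\frac{A^2}{D^n}.$$
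\item\label{p2} There is a graph of length at most $c_n\sqrt{AeD}$ all of whose pieces have area at most $c_nA/D^n$.
\end{enumerate}
\end{theorem}

For a plane curve we take $n=2$ and $e=d$. If the area is normalized to be $d^2$, then the curve can be cut into pieces of area at most $a$ along a graph of length $O(d^2a^{-1/4})$, for every $a$ larger than a universal constant. This is the behaviour of a \emph{four}-dimensional grid, and it cannot be improved.

\begin{proposition}\label{sharp}
There exist $c>0$ and smooth plane curves of arbitrarily large degree $d$, equipped with conformal metrics of area $d^2$, such that for $1\leq a\leq cd^2$, any graph whose pieces have area at most $a$ has length at least $c\,d^2a^{-1/4}$.
\end{proposition}

Theorem~\ref{partition} is a relative of the planar separator theorem of Lipton and Tarjan~\cite{LT} and of the polynomial partitioning of Guth and Katz~\cite{GK}.

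\subsection{Ideas of the proof of the main theorems}

We describe the case of a plane curve.
\begin{itemize}
\item We cut $Z$ along sets $\{|\sigma|=|\tau|\}$, where $\sigma$ and $\tau$ are random polynomials of degree $j$. Such a cut is the preimage of a great circle by a holomorphic map of degree at most $dj$. Its mean length is therefore $O(\sqrt{Adj})$ in any conformal metric.
\item The Gaussian measure must be adapted to the curve and to the metric, since $Z$ may for instance be very close to a multiple line. We use the balanced Hermitian product of Bourguignon, Li and Yau~\cite{BLY}. For this product, only a proportion $O(j^{-2})$ of the pairs of points are strongly correlated. Any other pair is separated by the cut with a definite probability, as in the random hyperplane rounding of Goemans and Williamson~\cite{GW}.
\item We use a bounded number of cuts at each of the degrees $j=1,2,4,\dots,D$. The coarse cuts separate the pairs which the fine ones miss, and the total length is a geometric sum. This is why no logarithm is lost.
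\item For $D=\alpha d$ with $\alpha$ small and fixed, the pieces have bounded hyperbolic area and the graph has length $O(\sqrt\alpha\, g)$. Since hyperbolic discs have a boundary comparable to their area, most pieces must contain short geodesics.
\end{itemize}

\paragraph{Organization of the paper.}
Section~\ref{direct} derives all the applications from Theorems~\ref{clifford} and~\ref{partition}. Section~\ref{cuts} gives the estimates for random cuts. Section~\ref{proofs} contains the proofs of these two theorems and of Proposition~\ref{sharp}, followed by two elementary lemmas on surfaces.

\section{Direct proofs}\label{direct}

\subsection{From sections to partitions}

\begin{definition}
Let $n\geq1$ and $\Lambda\geq1$. A compact Riemann surface of genus $g\geq 2$ is an \emph{$(n,\Lambda)$-curve} if it carries a line bundle $H$ of degree $e$ which satisfies~(\ref{growth}) for $1\leq j\leq J$, where the integer $J\geq 1$ is such that
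$$g\leq\Lambda J^n\qquad\text{and}\qquad eJ\leq\Lambda g.$$
\end{definition}

\begin{lemma}\label{examples}
Every smooth plane curve of degree $d\geq4$ is a $(2,4)$-curve. For every ample model there is $\Lambda$ such that, for $d$ large enough, all the transverse zero sets $Z(s)$ are $(n,\Lambda)$-curves.
\end{lemma}

\begin{preuve}
For a plane curve, take $H=\mathcal O(1)$ and $J=d-1$.

For an ample model, fix $j_0$ such that $H=L^{j_0}$ is very ample, and let $J=\lfloor d/2j_0\rfloor$. A general linear projection $X\to\C P^n$ is finite and surjective, so $h^0(X,H^j)\geq\binom{n+j}n$ for all $j$. The ideal sheaf $\mathcal I$ of $Z(s)$ has a Koszul resolution by the bundles $\Lambda^qE^*\otimes L^{-qd}$, $1\leq q\leq n-1$. By Serre duality and Serre vanishing, for $d$ large we have
$$H^i(X,\Lambda^qE^*\otimes L^{j_0j-qd})=0\qquad\text{for } i<n,\quad 0\leq j\leq J.$$
Hence $H^0(\mathcal I\otimes H^j)=H^1(\mathcal I\otimes H^j)=0$ for these $j$. Thus $Z(s)$ is connected and~(\ref{growth}) holds on it up to $J$. Finally $e\asymp d^{n-1}$, and $g\asymp d^n$ by the adjunction formula.
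\end{preuve}

The normalization of an irreducible plane curve of degree $d$ and geometric genus $g\geq\max(2,\delta d^2)$ is also a $(2,\Lambda)$-curve, with $\Lambda$ depending only on $\delta$. Propositions~\ref{hyperbolic} and~\ref{homology} below apply to it as well. Until the end of \S\ref{tohomology}, $C$ denotes constants which depend only on $n$ and $\Lambda$.

\begin{lemma}\label{separator}
There is $a_0=a_0(n,\Lambda)$ such that for every $a\geq a_0$, every hyperbolic $(n,\Lambda)$-curve contains a graph of length at most $C\,g\,a^{-1/2n}$ whose pieces have area at most $a$.
\end{lemma}

\begin{preuve}
Here $A=4\pi(g-1)$. If $a\geq A$, the empty graph is suitable. Otherwise let $D=\lceil(c_nA/a)^{1/n}\rceil$. With $a_0=4\pi c_n\Lambda$ we have $D\leq J$, and $D\leq 2(c_nA/a)^{1/n}\leq CJa^{-1/n}$. Hence $eD\leq Cga^{-1/n}$, and assertion~\ref{p2} of Theorem~\ref{partition} concludes.
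\end{preuve}

\subsection{From partitions to short geodesics}

We will use the following version of Bers' theorem. Any bound linear in the area and in the length of the boundary would suffice.

\begin{theorem}[Parlier~\cite{Par}]\label{bers}
A compact hyperbolic surface $Q$ with geodesic boundary, possibly empty, has a pants decomposition whose geodesics have length at most $\max(\ell(\partial Q),\area(Q))$.
\end{theorem}

\begin{proposition}\label{hyperbolic}
Let $Z$ be a hyperbolic $(n,\Lambda)$-curve and $R\geq1$. Then
$$\area\{\inj\geq R\}\leq C\,g\,R\,\mathrm e^{-R/2n},$$
and $Z$ has a pants decomposition with at most $C\,g\,R^{-1/2n}$ geodesics longer than $R$.
\end{proposition}

\begin{preuve}
Both statements are trivial for bounded $R$ after increasing $C$, so we assume that $R$ is large.

Let $\Gamma$ be given by Lemma~\ref{separator} for $a=\pi(\cosh R-1)$, and let $x\notin \Gamma$ satisfy $\inj(x)\geq R$. Consider the geodesic segments of length $R$ issued from $x$ which do not meet $\Gamma$. If their directions form a set of angular measure $\theta$, they sweep out a set of area $\theta(\cosh R-1)$ inside the piece containing $x$. Hence $\theta\leq\pi$, and the directions whose segment meets $\Gamma$ have measure at least $\pi$. On the other hand, since the geodesic flow preserves the Liouville measure, the unit tangent vectors whose segment of length $R$ meets $\Gamma$ have measure at most
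$$R\,\ell(\Gamma)\int_0^{2\pi}|\sin t|\,dt=4R\,\ell(\Gamma).$$
Therefore $\pi\area\{\inj\geq R\}\leq4R\,\ell(\Gamma)$, which is the first statement.

Now let $\Gamma$ be given by Lemma~\ref{separator} for $a=R/2$. Let $\Gamma'$ be the smooth boundary of a regular neighbourhood of $\Gamma$. If this neighbourhood is thin enough, then $\ell(\Gamma')\leq3\ell(\Gamma)$, and all the subsurfaces $P$ obtained by cutting $Z$ along $\Gamma'$ have area at most $a$. Cut $Z$ along the simple geodesics isotopic to the non-contractible components of $\Gamma'$. Each resulting surface $Q$ is the straightening of one of the $P$, in the sense of Lemma~\ref{straight}, and distinct $Q$ come from distinct $P$. By that lemma,
$$\ell(\partial Q)\leq\ell(\partial P)\qquad\text{and}\qquad\area(Q)\leq a+\ell(\partial P).$$
If $\ell(\partial P)\leq a$, Theorem~\ref{bers} cuts $Q$ into pairs of pants whose boundary geodesics have length at most $2a=R$. If $\ell(\partial P)>a$, we choose any pants decomposition of $Q$. The surfaces $Q$ of this second type have total area at most $\sum_P2\ell(\partial P)=4\ell(\Gamma')$, so they contain at most $2\ell(\Gamma')/\pi$ pairs of pants. Every geodesic longer than $R$ bounds one of these, which proves the second statement.
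\end{preuve}

Together with Lemma~\ref{examples}, this proves assertions~\ref{m2} and~\ref{m3} of Theorem~\ref{main}, and assertions~\ref{g1} and~\ref{g2} of Theorem~\ref{general}.

\begin{preuve}[ of Corollary~\ref{conformal}]
The curves of a pants decomposition span a subspace of dimension $g$ of $H_1(Z,\R)$. By Proposition~\ref{hyperbolic} there are therefore at least $(1-\ep/2)g$ disjoint and independent simple geodesics, of length bounded in terms of $\ep$ only. By the collar theorem~\cite[Theorem 4.1.1]{Bus}, they are the cores of disjoint annuli conformal to $\R/\Z\times(0,m)$, where $m=m(\ep)>0$.

For the given conformal metric, at most $\ep g/2$ of these annuli have area larger than $2A/(\ep g)$. By the Cauchy--Schwarz inequality, each of the others contains a circle $\R/\Z\times\{t\}$ whose squared length is at most $2A/(\ep gm)$. The class of this circle is Poincar\'e dual to the current $dt/m$ supported in the annulus, whose squared $L^2$-norm is $1/m$. This bounds the norm of the harmonic representative, which is the norm in the period lattice.
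\end{preuve}

\subsection{From partitions to homology}\label{tohomology}

\begin{proposition}\label{homology}
Let $Z$ be an $(n,\Lambda)$-curve, equipped with a smooth conformal Riemannian metric $h_0$ of area at most $\Lambda g$, for which every ball of radius $1$ has area at least $1/\Lambda$. Then for $R\geq 1$, the loops of $h_0$-length at most $R$ span a subspace of $H_1(Z,\R)$ of codimension at most $C\,g\,R^{-1/(2n+2)}$.
\end{proposition}

\begin{preuve}
Write $R=C_1a$, where $C_1=C_1(n,\Lambda)$ is a large constant. We may assume that $a\geq1$. If $a\geq J^{n+1}$, then $R\geq C_1g/\Lambda$, and Lemma~\ref{net} applied to the whole of $Z$ shows that the codimension is zero. Otherwise put $\alpha=a^{-1/(n+1)}$ and $D=\lceil\alpha J\rceil$, so that $D\leq J$ and $\alpha J\leq D\leq2\alpha J$.

Let $h$ be the sum of $h_0$ and of the hyperbolic metric. It is conformal, it dominates both, and its area is at most $Cg$. We measure lengths and areas with $h$. Assertion~\ref{p1} of Theorem~\ref{partition} gives a union of circles $\Gamma$ such that
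$$\ell(\Gamma)\leq Cg\sqrt\alpha,\qquad b_1(\Gamma)\leq Cg\alpha,\qquad\sum\area(P)^2\leq Cg\alpha^{-n}.$$
From now on, $P$ runs over the compact components of the complement of a thin open regular neighbourhood of $\Gamma$. Their boundaries have total length at most $3\ell(\Gamma)$, and consist of at most $b_0(\Gamma)+b_1(\Gamma)\leq2b_1(\Gamma)$ circles. Since $H_1(Z,Z\setminus\Gamma)\simeq H^1(\Gamma)$, the images of the spaces $H_1(P,\R)$ span a subspace of $H_1(Z,\R)$ of codimension at most $b_1(\Gamma)$.

Let $w(P)=\area(P)+\ell(\partial P)+b_0(\partial P)$. If $w(P)\leq3a$, then by Lemma~\ref{net} the image of $H_1(P,\R)$ lies in the span of the loops of $h_0$-length at most $R$, provided $C_1$ is large enough.

If $w(P)>3a$, the largest of the three terms of $w(P)$ exceeds $a$. The areas which exceed $a$ add up to at most $a^{-1}\sum\area(P)^2\leq Cg\alpha$. Hence
$$\sum_{w(P)>3a}w(P)\leq 3\big(Cg\alpha+3\ell(\Gamma)+2b_1(\Gamma)\big)\leq Cg\sqrt\alpha.$$
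By Lemma~\ref{straight} and the Gauss--Bonnet formula, the image of $H_1(P,\R)$ for such a piece has dimension at most $2+w(P)/2\pi\leq w(P)$. The codimension we are looking for is thus at most $Cg\sqrt\alpha=Cg\,a^{-1/(2n+2)}$.
\end{preuve}

\begin{preuve}[ of Theorem~\ref{fubini} and of assertion~\ref{g3} of Theorem~\ref{general}]
We apply Proposition~\ref{homology} to the restriction $h_0$ of $d\cdot g_\omega$, with $g_\omega=g_{FS}$ in the plane. Its area is a cohomological quantity of order $d^n\asymp g$. It remains to bound from below the area $v(r)$ of an intrinsic ball of radius $r$.

Embed $(X,g_\omega)$ isometrically in a Euclidean space and dilate by $\sqrt d$. Complex curves are minimal in $X$, so their mean curvature vector in the Euclidean space is bounded by a constant $K$ depending only on $(X,g_\omega)$. The divergence theorem, applied on the ball to the position vector based at its centre, gives $2v(r)\leq rv'(r)+Krv(r)$ for almost every $r$. Hence $\mathrm e^{Kr}v(r)/r^2$ is non-decreasing, and $v(1)\geq\pi \mathrm e^{-K}$.
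\end{preuve}

\subsection{From special divisors to systoles}

\begin{preuve}[ of assertion~\ref{m1} of Theorem~\ref{main}]
Let $j=\lfloor(d-3)/2\rfloor$. The line bundle $\mathcal O_Z(j)$ has degree $dj\leq d(d-3)/2=g-1$. It has at least $\frac12(j+1)(j+2)$ independent sections. This number is $(d^2-1)/8$ if $d$ is odd and $d(d-2)/8$ if $d$ is even, so it exceeds $d(d-3)/8=(g-1)/4$. Theorem~\ref{clifford} gives $\log\cosh(\sys(Z)/4)<2$.
\end{preuve}

\begin{preuve}[ of Corollary~\ref{special}]
Let $Z$ be a complete intersection of multidegree $(d_1,\dots,d_{n-1})$. Put $e=\prod d_i$ and $\sigma=\sum(d_i-1)$, so that $g-1=e(\sigma-2)/2$. If $\sigma<48$, the genus is bounded by a universal constant, hence so is the systole. Assume that $\sigma\geq48$.

Let $S$ be a sum of independent uniform variables on the sets $\{0,\dots,d_i-1\}$, and let $Y=S-\sigma/2$, which is symmetric. The Hilbert series of $Z$ is $e\,\E[t^S]/(1-t)^2$. Hence, for $j=\lfloor\sigma/2\rfloor-1$, the bundle $\mathcal O_Z(j)$ has degree at most $g-1$ and
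$$h^0(\mathcal O_Z(j))\geq e\,\E(j+1-S)_+\geq\frac e2\big(\E|Y|-1\big).$$
We have $\E Y^2=\frac1{12}\sum(d_i^2-1)\geq\max(\sigma/4,\sigma^2/12n)$ and $\E Y^4\leq3(\E Y^2)^2$. By H\"older's inequality, $\E|Y|\geq(\E Y^2/3)^{1/2}\geq\max(2,\sigma/6\sqrt n)$. Thus $h^0(\mathcal O_Z(j))\geq(g-1)/12\sqrt n$, and Theorem~\ref{clifford} proves the first assertion.

Let now $Z$ be a curve in a primitive class of a K3 surface $X$. We will prove that
\begin{equation}\label{k3}
\log\cosh(\sys(Z)/4)\leq2\,\frac{g-1}{g+3}.
\end{equation}
Since $H^1(X,\mathcal O(Z))=0$, the curve follows any small deformation of the pair $(X,\mathcal O(Z))$. The deformations with Picard group $\Z\cdot\mathcal O(Z)$ are dense~\cite[Chapter 6]{Huy}, and the systole is continuous. So we may assume that $\mathrm{Pic}(X)=\Z\cdot\mathcal O(Z)$.

Let $k\leq(g+3)/2$ be the gonality of $Z$. To a pencil of degree $k$, Lazarsfeld~\cite{Laz} associates a bundle $F$ of rank two on $X$, generically generated by its sections, such that
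$$\det F=\mathcal O(Z),\qquad c_2(F)=k,\qquad h^0(F)=g-k+3,\qquad h^0(F^*)=0.$$
We claim that $F$ has no subsheaf $\mathcal O(jZ)$ with $j\geq1$. Indeed, after saturation, the quotient would be of the form $\mathcal I\otimes\mathcal O(-iZ)$ with $i\geq0$ and $\mathcal I$ an ideal of points. Being generically generated, it would be $\mathcal O_X$, which contradicts $h^0(F^*)=0$. In particular $h^0(F(-Z))=0$, so that $h^0(F_{|Z})\geq(g+3)/2$.

The bundle $F_{|Z}$ has slope $g-1$. Suppose that it has a quotient line bundle $N$ of degree less than $g-1$. The kernel $F'$ of $F\to N$ is then a bundle on $X$ with $c_1(F')=0$ and
$$c_2(F')=k-(2g-2)+\deg N\leq k-g<0.$$
By Bogomolov's inequality $F'$ is unstable, so it contains some $\mathcal O(jZ)$ with $j\geq1$, which is impossible. Hence $F_{|Z}$ is semistable, and Theorem~\ref{clifford} gives~(\ref{k3}).
\end{preuve}

\begin{preuve}[ of Corollary~\ref{brill}]
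By Katz and Sabourau~\cite{KS}, there is $c'>0$ such that every genus $g\geq2$ contains a hyperbolic surface with systole at least $c'\log g$. By Theorem~\ref{clifford}, this surface satisfies the required inequality. Fix a rank, a degree and an integer $k$ which would violate it. The curves which carry a semistable bundle of this rank and degree with at least $k$ sections form a Zariski closed subset of the moduli space of curves. This follows from the boundedness of semistable bundles, Langton's semistable reduction theorem~\cite{Lan}, and the semicontinuity of $h^0$. These closed subsets are proper, and there are countably many of them.
\end{preuve}

\section{Random cuts}\label{cuts}

In this section $Z$ is a compact Riemann surface with a conformal metric $h$ of area $A$, and $\mu$ is the area measure divided by $A$.

\subsection{Balanced linear systems}

Let $M$ be a line bundle of degree $e$ on $Z$, and let $V\subset H^0(Z,M)$ be a subspace of dimension $N\geq2$. After removing its base points and choosing a basis, $V$ defines a holomorphic map $\Phi:Z\to\C P^{N-1}$ of degree at most $e$, whose image lies in no hyperplane. For $x\in Z$, we denote by $v_x\in\C^N$ a unit vector in the line $\Phi(x)$. The next lemma is due to Bourguignon, Li and Yau~\cite{BLY}. We include its short proof.

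\begin{lemma}\label{balanced}
The basis of $V$ can be chosen so that $\int_Z|\langle v_x,u\rangle|^2d\mu(x)=1/N$ for every unit vector $u\in\C^N$.
\end{lemma}

\begin{preuve}
Start with any basis. For $|u|=1$, the functions $x\mapsto\log|\langle v_x,u\rangle|^2$ are non-positive and subharmonic up to a fixed smooth form. Their maxima are bounded below, because $\Phi(Z)$ lies in no hyperplane. So they are bounded in $L^1(\mu)$, say by $K$. For $T\in SL_N(\C)$, set
$$\mathcal F(T)=\int_Z\log|Tv_x|^2d\mu(x).$$
There is a unit vector $u$ such that $|Tv|\geq\|T\|\,|\langle v,u\rangle|$ for all $v$, hence $\mathcal F(T)\geq2\log\|T\|-K$. Thus $\mathcal F$ attains its minimum, and after a change of basis it does so at the identity. Differentiating there gives $\int\langle Bv_x,v_x\rangle d\mu=0$ for every traceless Hermitian matrix $B$. We conclude by taking $B=uu^*-\mathrm{Id}/N$.
\end{preuve}

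We fix such a basis. We say that $x,y\in Z$ are \emph{close for $V$} if $|\langle v_x,v_y\rangle|^2>1/2$. By Lemma~\ref{balanced} and Markov's inequality,
\begin{equation}\label{close}
\forall x\in Z,\qquad\mu\{y\in Z\mid x\text{ and }y\text{ are close for }V\}\leq\frac2N.
\end{equation}

\subsection{Length and complexity of a cut}

Let $\sigma$ and $\tau$ be independent standard complex Gaussian linear forms on $\C^N$. The \emph{random cut} associated with $V$ is defined as follows. Almost surely, $x\mapsto[\sigma(v_x):\tau(v_x)]$ extends to a non-constant holomorphic map $f:Z\to\C P^1$ of degree at most $e$. We identify $\C P^1$ with the unit sphere, and let $\gamma$ be the preimage by $f$ of the equator $\{|z_0|=|z_1|\}$. Two points are \emph{separated} by $\gamma$ if $f$ sends them to opposite open hemispheres. They then lie in different pieces of any graph containing $\gamma$.

The law of $(\sigma,\tau)$ is invariant under $U(2)$. Hence $\gamma$ has the same law as the preimage by $f$ of a uniform great circle independent of $f$. In particular, $\gamma$ is almost surely a disjoint union of at most $e$ real analytic circles.

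\begin{proposition}\label{cut}
There is a universal constant $0<p<1$ such that the following holds.
\begin{enumerate}
\item\label{c1} Two points which are not close for $V$ are separated by $\gamma$ with probability at least $p$.
\item\label{c2} For every conformal metric $h'$ and every open set $U\subset Z$,
$$\E\,\ell_{h'}(\gamma\cap U)\leq\sqrt{\pi e\area_{h'}(U)}.$$
\item\label{c3} Any fixed graph almost surely meets $\gamma$ in a finite set. If $\gamma'$ is an independent random cut, associated with a linear system of degree $e'$, then $\E\,\#(\gamma\cap\gamma')\leq2\sqrt{ee'}$.
\end{enumerate}
\end{proposition}

\begin{preuve}
The probability in assertion~\ref{c1} depends only on $t=|\langle v_x,v_y\rangle|$, and it does so continuously. It is positive for $t<1$, because the Gaussian vector $(\sigma(v_x),\sigma(v_y),\tau(v_x),\tau(v_y))$ is then non-degenerate. So it is bounded below on $[0,1/\sqrt2]$.

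For assertion~\ref{c2}, fix $f$ and average over the great circle. In a local coordinate $z$, write $h'=\rho^2|dz|^2$, write $\lambda^2|dz|^2$ for the pull-back of the round metric by $f$, and let $dm$ be the Lebesgue measure. The average of the arc length measures of the great circles is one half of the area measure of the sphere. Since $f$ is conformal, the mean length is therefore
$$\frac12\int_U\rho\lambda\,dm\leq\frac12\Big(\int_U\rho^2dm\Big)^{1/2}\Big(\int_Z\lambda^2dm\Big)^{1/2}\leq\frac12\sqrt{4\pi e\area_{h'}(U)}.$$

For assertion~\ref{c3}, fix $f$ again. By Crofton's formula on the sphere, the mean number of points of $\gamma$ on a graph is $1/\pi$ times the length of this graph for the metric $\lambda^2|dz|^2$. This number is finite. Moreover, this metric has area at most $4\pi e$. So by assertion~\ref{c2} applied to $\gamma'$, the mean length of $\gamma'$ for it is at most $2\pi\sqrt{ee'}$.
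\end{preuve}

\section{Proofs of the main theorems}\label{proofs}

\subsection{The partition theorem}

In this paragraph, $C$ denotes constants which depend only on $n$.

\begin{preuve}[ of Theorem~\ref{partition}]
Replacing $D$ by the largest power of two not exceeding it only affects $c_n$, so we assume that $D=2^I$. For $0\leq i\leq I$, choose a subspace $V_i\subset H^0(Z,H^{2^i})$ of dimension $N_i=\binom{n+2^i}n$, and balance it with respect to $\mu$. Note that
$$N_i\geq2\qquad\text{and}\qquad\frac{2^{ni}}{n!}\leq N_i\leq(n+1)2^{ni}.$$
Fix an integer $m=m(n)$ such that $(1-p)^m\leq2^{-n-1}$. For each $i$, take $m$ random cuts associated with $V_i$, all the cuts being independent. Their union $\Gamma$ is almost surely a graph.

\medskip\noindent{\bf Length and complexity.}
By assertion~\ref{c2} of Proposition~\ref{cut},
$$\E\,\ell(\Gamma)\leq m\sum_{i=0}^I\sqrt{\pi2^ieA}\leq C\sqrt{AeD}.$$
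Adding to a graph a circle which meets it in $q$ points increases $b_1$ by at most $q+1$. So $b_1(\Gamma)$ is at most the number of circles plus the number of pairwise intersections of the cuts. By assertion~\ref{c3},
$$\E\,b_1(\Gamma)\leq m\sum_{i=0}^I2^ie+\Big(m\sum_{i=0}^I\sqrt{2^ie}\Big)^2\leq CeD.$$

\noindent{\bf Size of the pieces.}
The sum $\sum_P\mu(P)^2$ is the $\mu\otimes\mu$-measure of the set of pairs of points which lie in the same piece. For a pair $(x,y)$, let $i(x,y)$ be the largest $i$ such that $x$ and $y$ are close for $V_i$, with $i(x,y)=-1$ if there is none. By~(\ref{close}),
$$\mu\otimes\mu\{i(x,y)=i\}\leq 2\,n!\,2^{-ni}\qquad\text{for } 0\leq i\leq I,$$
and this bound is trivially true for $i=-1$. If $i(x,y)=i$, each of the $m(I-i)$ cuts of the levels $i+1,\dots,I$ separates $x$ from $y$ with probability at least $p$, independently of the others. Therefore
$$\E\sum_P\mu(P)^2\leq\sum_{i=-1}^I2\,n!\,2^{-ni}\,2^{-(n+1)(I-i)}=\frac{2\,n!}{D^n}\sum_{i=-1}^I2^{-(I-i)}\leq\frac{4\,n!}{D^n}.$$
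By Markov's inequality, with probability at least $1/4$ the three quantities are simultaneously at most four times their means. This proves assertion~\ref{p1}.

\medskip\noindent{\bf Removing the large pieces.}
Put $N=N_I$, and call a piece \emph{large} if its measure exceeds $4/N$. Starting from the graph $\Gamma_0$ just obtained, we construct graphs $\Gamma_0\subset\Gamma_1\subset\cdots$. Let $U_t$ be the union of the large pieces of $\Gamma_t$, and let $\Psi_t$ be the sum of the squares of their measures. Then
\begin{equation}\label{large}
\Psi_0\leq\frac CN\qquad\text{and}\qquad\mu(U_t)\leq\frac N4\Psi_t.
\end{equation}
Suppose that $U_t$ is not empty. Let $\gamma$ be a new random cut associated with $V_I$, and set $\Gamma_{t+1}=\Gamma_t\cup(\gamma\cap U_t)$, which is almost surely a graph. If $P$ is a large piece of $\Gamma_t$, then by~(\ref{close}) the close pairs in $P\times P$ have measure at most $2\mu(P)/N\leq\mu(P)^2/2$. Each other pair is separated with probability at least $p$. Hence
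$$\E\,\Psi_{t+1}\leq\Big(1-\frac p2\Big)\Psi_t,\qquad\text{while}\qquad\E\,\ell(\gamma\cap U_t)\leq\sqrt{\pi AeD\,\mu(U_t)}.$$
By Markov's inequality, $\Psi_{t+1}\leq(1-p/4)\Psi_t$ with probability at least $p/4$, and the length exceeds $8/p$ times its mean with probability at most $p/8$. So we can fix $\gamma$ such that
$$\Psi_{t+1}\leq\Big(1-\frac p4\Big)\Psi_t\qquad\text{and}\qquad\ell(\gamma\cap U_t)\leq C\sqrt{AeD\,\mu(U_t)}.$$
As long as there is a large piece we have $\Psi_t>(4/N)^2$, so the construction stops after finitely many steps. By~(\ref{large}), $\mu(U_t)\leq C(1-p/4)^t$, so the added lengths sum to at most $C\sqrt{AeD}$. All the pieces of the last graph have measure at most $4/N\leq4\,n!/D^n$. This proves assertion~\ref{p2}.
\end{preuve}

\begin{preuve}[ of Proposition~\ref{sharp}]
Let $T$ be an elliptic curve. The Weierstrass function defines a quotient map of degree $8$,
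$$\pi:T\times T\to\mathrm{Sym}^2\,\C P^1=\C P^2.$$
Multiplication by an integer $k\geq2$ descends to a Latt\`es map $\phi_k:\C P^2\to\C P^2$, of algebraic degree $k^2$ and topological degree $k^4$. Let $\Delta$ be a very general line, with a round metric of area $1$. By Bertini's theorem, $Y=\pi^{-1}(\Delta)$ and all the curves $Z_k=\phi_k^{-1}(\Delta)$ are smooth. The curve $Z_k$ has degree $d=k^2$. We equip it with the pull-back of the metric of $\Delta$ by $\phi_k$, which has area $d^2$.

The curve $Y_k=\pi^{-1}(Z_k)$ is the preimage of $Y$ under multiplication by $k$. Since $Y$ is ample, $\pi_1(Y)$ surjects onto $\pi_1(T\times T)=\Z^4$. So $Y_k\to Y$ is a connected unramified covering with group $(\Z/k\Z)^4$. The metric induced on $Y_k$ is the lift of a fixed metric on $Y$ with finitely many conical points.

Tile $Y_k$ by the translates of a fixed fundamental polygon. Let $U\subset Y_k$ be an open set bounded by a graph, of area at most $8a$. Let $W\subset(\Z/k\Z)^4$ be the set of tiles more than half covered by $U$, and let $\partial W$ be its edge boundary in the standard Cayley graph. We apply the relative isoperimetric inequality in the translates of a fixed connected domain of the $\Z^4$-covering of $Y$, which contains a tile and its eight neighbours for this graph. It shows that $|\partial W|$, and the area of the part of $U$ outside the tiles of $W$, are both at most $C\ell(\partial U)$, with $C$ independent of $k$.

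If $a\leq cd^2$ with $c$ small, then $|W|\leq Ca\leq k^4/2$. The isoperimetric inequality in the discrete torus~\cite{BL} then gives $|W|^{3/4}\leq C|\partial W|$. Altogether,
$$\area(U)\leq C\big(\ell(\partial U)+|W|\big)\leq Ca^{1/4}\ell(\partial U).$$
Now let $\Gamma\subset Z_k$ be a graph whose pieces have area at most $a$. Summing this inequality over the preimages $U$ of the pieces, we obtain $8d^2\leq Ca^{1/4}\cdot16\,\ell(\Gamma)$.
\end{preuve}

\subsection{The Clifford inequality}

\begin{preuve}[ of Theorem~\ref{clifford}]
The stable Jordan--H\"older factors of $F$ have the same slope as $F$, and $h^0$ is subadditive. So we may assume that $F$ is stable. Let $r$ be its rank, and write its slope as $\alpha(2g-2)$, with $\alpha\leq1/2$. By the theorem of Narasimhan and Seshadri~\cite{NS}, $F$ has a Hermitian metric whose curvature is scalar, and equal to $\alpha$ times the curvature of the hyperbolic metric on the canonical bundle.

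Let $x\in Z$ and $R=\sys(Z)/2$. The ball $B(x,R)$ is isometric to the disc $\{|z|<\tanh(R/2)\}$ with the metric $4|dz|^2/(1-|z|^2)^2$. On this disc $F$ has a holomorphic frame in which
$$|s|^2=(1-|z|^2)^{2\alpha}\sum_{i=1}^r|s_i(z)|^2.$$
Let $s\in H^0(Z,F)$. Since $2\alpha\leq1$, the mean value inequality on concentric circles gives
$$\int_Z|s|^2\geq|s(x)|^2\int_{|z|<\tanh(R/2)}\frac{4\,dm(z)}{1-|z|^2}=8\pi\log\cosh(R/2)\,|s(x)|^2.$$
Let $(S_k)_k$ be an orthonormal basis of $H^0(Z,F)$. For a unit vector $\xi\in F_x$, the sum $\sum_k|\langle S_k(x),\xi\rangle|^2$ is the squared norm of the linear form $s\mapsto\langle s(x),\xi\rangle$. Summing over an orthonormal basis of $F_x$, we get
$$\sum_k|S_k(x)|^2\leq\frac r{8\pi\log\cosh(R/2)}.$$
The theorem follows by integration over $Z$, whose area is $4\pi(g-1)$.
\end{preuve}

\subsection{Some simple lemmas}

Let $P$ be a compact connected subsurface with smooth boundary of a closed hyperbolic surface $Z$. Let $\widehat P$ be the union of $P$ and of those components of its complement which are discs. Suppose that $P$ is not contained in a disc and that $\widehat P$ is not an annulus. Then the interior of $\widehat P$ is isotopic to the interior of a hyperbolic surface $Q$ with geodesic boundary, possibly empty, which we call the \emph{straightening} of $P$. In the two excluded cases, the image of $H_1(P,\R)$ in $H_1(Z,\R)$ has dimension at most one.

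\begin{lemma}\label{straight}
We have $\ell(\partial Q)\leq\ell(\partial P)$ and $\area(Q)\leq\area(P)+\ell(\partial P)$.
\end{lemma}

\begin{preuve}
The first inequality holds because a closed geodesic is the shortest curve in its free homotopy class. Let $\beta$ be a component of $\partial P$. If $\beta$ bounds a disc, this disc has area at most $\ell(\beta)$ by the isoperimetric inequality of the hyperbolic plane.

Otherwise, lift $\beta$ to the associated annular covering, with metric $dr^2+\cosh^2r\,dt^2$. The area form is $d(\sinh r\,dt)$. The form $\sinh r\,dt$ has norm less than $1$ and vanishes on the closed geodesic. So the algebraic area swept by an isotopy from $\beta$ to this geodesic has absolute value at most $\ell(\beta)$. The difference $\area(Q)-\area(P)$ is the sum of these contributions.
\end{preuve}

\begin{lemma}\label{net}
Let $Z$ be a closed Riemannian surface in which every ball of radius $1$ has area at least $1/\Lambda$, with $\Lambda\geq 1$. Let $P\subset Z$ be a compact subsurface with smooth boundary, and put $w=\area(P)+\ell(\partial P)+b_0(\partial P)$. Then every loop in $P$ is homologous in $Z$ to a sum of loops of length at most $18+9\Lambda w$.
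\end{lemma}

\begin{preuve}
Let $S\subset P$ be a maximal set of points at mutual distance at least $4$ in $Z$. Around the points of $S$ at distance at least $1$ from $\partial P$, the unit balls are disjoint and contained in $P$. So there are at most $\Lambda\area(P)$ such points. Each other point of $S$ is within distance $1$ of a point of $\partial P$, and these boundary points are at mutual distance at least $2$. So there are at most $b_0(\partial P)+\ell(\partial P)/2$ of them. Hence $|S|\leq\Lambda w$.

Join by a shortest path any two points of $S$ at distance at most $9$. This defines an abstract graph $G$ mapped to $Z$. Cut a loop of $P$ into arcs of length at most $1$, and join their endpoints to $S$ by paths of length at most $4$. Modulo loops of length at most $18$, the loop is then homologous to a cycle of $G$. This cycle is a sum of simple cycles, each of which has at most $|S|$ edges and hence length at most $9|S|$.
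\end{preuve}

\end{document}
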